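\documentclass[11pt,fleqn]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[square,numbers]{natbib}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\G{\mathcal{G}}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}
\title{Uniqueness of the ground state pair for one-dimensional\\ long-range spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Ising spin glass on $\Z$ with independent centered Gaussian couplings of variance $|i-j|^{-2\alpha}$. For every $\alpha>1$, we prove that there are almost surely exactly two infinite-volume ground states, which differ by a global flip. Boundary conditions are allowed to depend on the couplings. In particular the ground state metastate is trivial, which Read proved for $\alpha>3/2$ and left open for $1<\alpha\leq 3/2$. The threshold is sharp, by a theorem of Gandolfi, Newman and Stein. In the proof, a random drift inequality is iterated backward, and then used only at favourable places of the environment, a selection step used by Truquet for Markov chains in random environments. The drift inequality comes from a bound of order $|i-j|^{\alpha-1}$ on the susceptibility of a pair of spins, uniform in the temperature and in all exterior constraints.
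\end{abstract}

\section{Introduction}
Let $(J_{ij})_{i<j}$ be independent centered Gaussian variables indexed by the pairs of integers, with $J_{ji}=J_{ij}$ and variances $|i-j|^{-2\alpha}$. A spin configuration $\sigma\in\{-1,1\}^{\Z}$ has formal energy $-\sum_{i<j}J_{ij}\sigma_i\sigma_j$. It is called a ground state if this energy cannot be lowered by flipping finitely many spins, that is, if
\begin{equation}\label{model}
\sum_{i\in D,\ j\notin D}J_{ij}\sigma_i\sigma_j\geq 0\quad\mbox{for every finite } D\subset\Z.
\end{equation}
Solutions of (\ref{model}) come in pairs $\pm\sigma$. The purpose of this paper is to count them.

The model was studied by Kotliar, Anderson and Stein \cite{KAS}, who predicted that there is no phase transition when $\alpha>1$. At positive temperature, Khanin \cite{Khanin} proved uniqueness of the Gibbs measure for $\alpha>3/2$. Campanino, Olivieri and van Enter \cite{COE} reached $\alpha>1$ for boundary conditions chosen independently of the couplings. See also \cite[Appendix B]{Read2}, and \cite{EEL} for the distinction between these two kinds of uniqueness. In the other direction, Gandolfi, Newman and Stein \cite{GNS} showed that for $1/2<\alpha\leq 1$ there are almost surely uncountably many ground states.

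The closest work to ours is that of Read \cite{Read}. It concerns the ground state metastate, which records the frequencies with which ground states appear in large finite boxes. Read proved that for $\alpha>3/2$ the metastate is unique and carried by a single pair. For $1<\alpha\leq3/2$, he obtained triviality conditionally on a convergence hypothesis for quantities akin to domain wall energies, and he supported the hypothesis with scaling arguments. To our knowledge this range has remained open. We settle it in a stronger form, since we show that (\ref{model}) has only one pair of solutions, whether or not they are seen by a metastate.

The difficulty is to control the interaction across a cut of the line. Its part coming from couplings of length between $r$ and $2r$ has standard deviation of order $r^{1-\alpha}$ for a fixed configuration. Its maximum over all configurations is of order $r^{3/2-\alpha}$, which explains the exponent $3/2$. At inverse temperature $\beta$ one can go below this exponent by Jensen's inequality, since adding an independent Gaussian interaction of variance $v$ changes the mean free energy by at most $\beta v/2$. This bound says nothing when $\beta=\infty$.

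Our selection of favourable places follows Truquet \cite{Truquet}. For Markov chains in a stationary environment, he replaces the Doeblin type conditions of Kifer \cite{Kifer} by a drift condition and a small set condition with random coefficients. He then uses the coupling only at those times where the environment keeps both sets of coefficients under control. Such times recur by the ergodic theorem, so their probability needs no quantitative lower bound. A ground state is not a Markov chain, and the theorems of \cite{Truquet} do not apply to it, but the two arguments resemble each other. The logarithm of the size of a box plays the role of backward time, and the interaction of a ground state across the boundary of the box is the drift function. Small sets correspond to boxes whose short boundary couplings are all very weak. The new ingredient is the estimate that produces the drift inequality.

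Section \ref{S2} states the uniqueness theorem, and Section \ref{S3} the susceptibility bound on which it rests. Three applications are given in Section \ref{S4}. Section \ref{S5} contains the proofs, except for that of a key lemma, which is given in the Appendix, Section \ref{S6}.

\section{Assumptions and uniqueness result}\label{S2}
An edge is a pair $e=\{i,j\}$ of distinct integers. We write $|e|=|i-j|$, $J_e=J_{ij}$, $v_e=\E J_e^2$ and $\sigma_e=\sigma_i\sigma_j$. Intervals are intervals of integers. For a finite set $\Lambda\subset\Z$, let $E(\Lambda)$ be the set of edges with both endpoints in $\Lambda$, and $\partial\Lambda$ the set of edges with exactly one. For a set $F$ of edges, put
$$W_F(\sigma)=\sum_{e\in F}J_e\sigma_e,\qquad H_\Lambda=W_{E(\Lambda)}.$$
With this sign convention, low energy means large $H_\Lambda$, and (\ref{model}) reads $W_{\partial D}(\sigma)\geq0$. The set of its solutions is denoted by $\G(J)$. We work under two assumptions.

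\begin{description}
\item[A1] The $J_e$ are independent centered Gaussian variables, and $v_e$ depends only on $|e|$.
\item[A2] There are $\alpha>1$ and $\kappa\geq1$ such that $|e|^{-2\alpha}\leq v_e\leq\kappa|e|^{-2\alpha}$ for every edge $e$.
\end{description}

\paragraph{Notes}
\begin{enumerate}
\item Multiplying all couplings by a positive constant does not change $\G(J)$. Hence {\bf A2} only asks that the variances be comparable to a power law.
\item Almost surely $\sum_j|J_{ij}|<\infty$ for every $i$, and we restrict ourselves to this event. Each $W_{\partial D}$ is then continuous on $\{-1,1\}^\Z$, so that $\G(J)$ is compact. It is not empty, because it contains the limit points of maximizers of $H_{[-N,N]}$.
\item If $\phi(J,\sigma)$ is Borel in $J$ and continuous in $\sigma$, then $\max_{\sigma\in\G(J)}\phi(J,\sigma)$ is Borel. Indeed, by compactness it is the decreasing limit, as $q\to\infty$, of
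$$\max_{\sigma}\Big[\phi(J,\sigma)-q\sum_{D\subset[-q,q]}W_{\partial D}(\sigma)^-\Big],$$
and this maximum is a supremum over a countable dense set. This covers all questions of measurability below.
\end{enumerate}

\begin{theo}\label{main}
Under {\bf A1--A2}, there is almost surely a configuration $\sigma^*=\sigma^*(J)$ such that $\G(J)=\{\sigma^*,-\sigma^*\}$.
\end{theo}

The condition $\alpha>1$ cannot be relaxed. The theorem of \cite{GNS} concerns couplings $J_{ij}=c_{j-i}Z_{ij}$, where the $Z_{ij}$ are i.i.d. with mean zero and variance one. It gives uncountably many ground states, almost surely, as soon as $\sum|c_r|=\infty$ and $\sum c_r^2<\infty$.

Our proof uses both the Gaussian law and the absence of an external field. It gives no useful rate for the convergence of finite-volume ground states.

\section{A susceptibility bound for general weights}\label{S3}
The next result needs neither translation invariance nor an upper bound on the variances.

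\begin{description}
\item[A3] The $J_e$ are independent centered Gaussian variables with $v_e\geq|e|^{-2\alpha}$, where $\alpha>1$.
\end{description}

Let $\Lambda\subset\Z$ be finite, let $\beta>0$, and let $\rho:\{-1,1\}^\Lambda\to[0,\infty)$ be a weight that is not identically zero. The Gibbs average associated with $\rho$ and a Hamiltonian $H$ is
$$\langle f\rangle=\frac{\sum_\sigma f(\sigma)\rho(\sigma)e^{\beta H(\sigma)}}{\sum_\sigma\rho(\sigma)e^{\beta H(\sigma)}}.$$

\begin{theo}\label{susc}
Suppose that {\bf A3} holds. There is a constant $C_0$, depending only on $\alpha$, with the following property. For all $i<j$, every finite $\Lambda\supset[i,j]$, every $\beta>0$ and every deterministic weight $\rho$, the Gibbs average associated with $\rho$ and $H_{[i,j]}$ satisfies
\begin{equation}\label{key}
\beta\,\E\left[1-\langle\sigma_i\sigma_j\rangle^2\right]\leq C_0|i-j|^{\alpha-1}.
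\end{equation}
\end{theo}

By conditioning, the same bound holds for a random weight that is independent of the couplings in $E([i,j])$. The weight may thus contain the other couplings, external fields and hard constraints. This freedom is what allows a proof by induction.

\paragraph{Note.} The nearest-neighbour couplings alone give a bound of order $|i-j|$ in (\ref{key}). By formula (\ref{ibp}) below, the mean interaction across a cut is then at most of order $\sum_r r^{2-2\alpha}$, which is finite only for $\alpha>3/2$. With (\ref{key}), this series becomes $\sum_r r^{-\alpha}$. The gain expresses that long couplings deplete the large excitations of low energy. A mechanism of this kind is familiar in physics from the Coulomb gap of Efros and Shklovskii \cite{ES}.

\section{Applications}\label{S4}
In this section, {\bf A1--A2} are in force.

\subsection{Finite-volume ground states and the metastate}
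Let $\Lambda$ be finite and $\tau\in\{-1,0,1\}^{\Z\setminus\Lambda}$. A $(\Lambda,\tau)$-ground state is a maximizer on $\{-1,1\}^\Lambda$ of
$$H_\Lambda(\sigma)+\sum_{i\in\Lambda,\ j\notin\Lambda}J_{ij}\sigma_i\tau_j.$$
The choice $\tau=0$ is the free boundary condition.

\begin{prop}\label{finite}
Almost surely, for every finite $\Delta\subset\Z$ there is an integer $N$ such that, for every finite $\Lambda\supset[-N,N]$ and every $\tau$, each $(\Lambda,\tau)$-ground state coincides on $\Delta$ with $\sigma^*$ or with $-\sigma^*$.
\end{prop}

\paragraph{Note.} Up to a global flip, finite-volume ground states therefore converge along the whole sequence of volumes. Every metastate built from them is the point mass at the pair $\{\sigma^*,-\sigma^*\}$. This is the conclusion of \cite{Read}, now for all $\alpha>1$ and without any convergence hypothesis.

\subsection{The limit of zero temperature}
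\begin{prop}\label{cold}
Almost surely, for every choice of infinite-volume Gibbs measures $\mu_\beta$ at inverse temperatures $\beta>0$ and every finite $\Delta\subset\Z$,
$$\lim_{\beta\to\infty}\mu_\beta\left(\sigma|_\Delta=\sigma^*|_\Delta\ \mbox{ or }\ \sigma|_\Delta=-\sigma^*|_\Delta\right)=1.$$
\end{prop}

\subsection{Domain wall energies}
For $i<j$ and a finite set $\Lambda\supset[i,j]$, let
$$\Gamma_{ij}=\max_{\sigma_i\sigma_j=1}H_\Lambda(\sigma)-\max_{\sigma_i\sigma_j=-1}H_\Lambda(\sigma).$$
Thus $|\Gamma_{ij}|$ is the least energy needed to reverse the relative orientation of the spins at $i$ and $j$.

\begin{prop}\label{wall}
The law of $\Gamma_{ij}$ has a density bounded by $\frac14C_0|i-j|^{\alpha-1}$.
\end{prop}

\paragraph{Note.} Scaling theory \cite{BMY,FH} predicts that $|\Gamma_{ij}|$ is of order $|i-j|^{1-\alpha}$ when $1<\alpha<2$. Proposition \ref{wall} gives the lower bound in this prediction. We do not prove the upper bound.

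\section{Proof of the results}\label{S5}
From now on, $C$ denotes a finite constant which depends only on $\alpha$ and $\kappa$ and may change from line to line.

\subsection{Proof strategy}
For a finite set $\Lambda$, define the gap of a configuration and the drift function by
$$g_\Lambda(\sigma)=\max H_\Lambda-H_\Lambda(\sigma),\qquad U(\Lambda)=\max_{\sigma\in\G(J)}W_{\partial\Lambda}(\sigma).$$
We claim that
\begin{equation}\label{gap}
0\leq g_\Lambda(\sigma)\leq W_{\partial\Lambda}(\sigma)\leq U(\Lambda),\qquad\sigma\in\G(J).
\end{equation}
To see this, let $\eta$ agree with $\sigma$ outside $\Lambda$ and maximize $H_\Lambda$ inside. Flipping all the spins of $\eta$ in $\Lambda$ preserves $H_\Lambda$ and changes the sign of $W_{\partial\Lambda}$, so we may assume that $W_{\partial\Lambda}(\eta)\geq0$. If $D$ is the set where $\eta$ and $\sigma$ differ, then
$$(H_\Lambda+W_{\partial\Lambda})(\sigma)-(H_\Lambda+W_{\partial\Lambda})(\eta)=2W_{\partial D}(\sigma)\geq0,$$
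and (\ref{gap}) follows.

Theorem \ref{susc} will give a converse: a configuration with a small gap in a large box interacts weakly across the boundary of a smaller box. Together with (\ref{gap}), this is a drift inequality for $U$, whose backward iteration bounds $\E U$ uniformly. We prove these estimates conditionally on the short couplings across the boundary of one box. When these couplings are tiny, $U$ is likely to be small for that box. Ergodicity then provides arbitrarily large boxes with small $U$, and such boxes force all ground states to agree.

\subsection{Proof of Theorem \ref{susc}}
For a random Gibbs average, set
$$d(i,j)=\beta\,\E\left[1-\langle\sigma_i\sigma_j\rangle^2\right],$$
and write $d(e)=d(i,j)$ for $e=\{i,j\}$. If $\sigma$ and $\sigma'$ are independent samples from the Gibbs measure, then $1-\langle\sigma_i\sigma_j\rangle^2$ is twice the probability that $\sigma_i\sigma_i'\neq\sigma_j\sigma_j'$. Hence $d$ satisfies the triangle inequality. Next, suppose that $J_e$ enters the Hamiltonian through the term $tJ_e\sigma_e$ and is independent of everything else. Gaussian integration by parts gives
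\begin{equation}\label{ibp}
\E\left[J_e\langle\sigma_e\rangle\right]=t\,v_e\,d(e).
\end{equation}

For an integer $r\geq1$, let $X(r)\in[0,\infty]$ be the supremum of the left side of (\ref{key}) over all $i,j$ with $0<j-i\leq r$, all $\Lambda$, $\beta$, $\rho$, and all variances allowed by {\bf A3}. Put $X(0)=0$. By conditioning, $d(i,j)\leq X(|i-j|)$ whenever the couplings inside $[i,j]$ satisfy {\bf A3} and are independent of the remaining factors of the Gibbs weight. The following lemma is proved in the Appendix.

\begin{lem}\label{block}
Let $A,B\subset\Lambda$ be disjoint intervals of diameter at most $\ell$. Let $F$ be the set of edges between $A$ and $B$, and $v=\sum_{e\in F}v_e$. Suppose that the couplings in $E(A)\cup E(B)\cup F$ satisfy {\bf A3}. For the Gibbs average associated with a deterministic weight $\rho$ and the Hamiltonian $H_A+H_B+W_F$, we have
$$d(i,j)\leq10X(\ell)+3v^{-1/2},\qquad i\in A,\ j\in B.$$
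\end{lem}

Let $K=\max(3,20^{1/(\alpha-1)})$ and $C_0=6K$. We show by induction that $X(r)\leq C_0r^{\alpha-1}$. This holds for $r=0$. Let $r\geq1$, and consider the setting of Theorem \ref{susc} with $0<s=j-i\leq r$. Put $\ell=\lfloor s/K\rfloor$, $A=[i,i+\ell]$ and $B=[j-\ell,j]$. These intervals are disjoint, $\ell<r$, and
$$v\geq(\ell+1)^2s^{-2\alpha}\geq K^{-2}s^{2-2\alpha}.$$
We condition on the couplings outside $E(A)\cup E(B)\cup F$ and apply Lemma \ref{block}. The induction hypothesis gives
$$d(i,j)\leq10C_0(s/K)^{\alpha-1}+3Ks^{\alpha-1}\leq(C_0/2+3K)s^{\alpha-1}\leq C_0r^{\alpha-1}.$$
This completes the induction.$\square$

\subsection{Control of the random environment}\label{env}
Let $\Lambda_m=[-2^m,2^m-1]$ and $U_m=U(\Lambda_m)$. Fix an even integer $R\geq2$ and an integer $n$ with $2^n\geq R$, and let
$$S=\{e\in\partial\Lambda_n:|e|\leq R\}.$$
Note that $S\subset E(\Lambda_{n+1})$. We denote by $\P_S$ and $\E_S$ the probability and the expectation when the couplings in $S$ are frozen at arbitrary real values, the other couplings keeping their law. It is essential that the constants below do not depend on $n$, on $R$ or on the frozen values. We first check that freezing does not destroy the bound (\ref{key}).

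\begin{lem}\label{frozen}
Let $m>n$. Suppose that the couplings in $S$ are deterministic and that the other ones satisfy {\bf A3}. For the Gibbs average on $\Lambda_m$ with weight $1$ and Hamiltonian $H_{\Lambda_m}$, and for every $\beta>0$,
$$d(e)\leq C|e|^{\alpha-1},\qquad e\in E(\Lambda_m)\setminus S.$$
\end{lem}

\paragraph{Proof of Lemma \ref{frozen}}
The box $\Lambda_m$ is the union of three intervals: $\Lambda_n$, the part on its left and the part on its right. Each has at least $R$ sites and contains no edge of $S$. If $i$ and $j$ lie in the same one, Theorem \ref{susc} gives $d(i,j)\leq C_0|i-j|^{\alpha-1}$.

Now let $x\in\{-2^n,2^n\}$, so that $x-1$ and $x$ lie in different intervals. Take
$$A=[x-R,x-R/2-1],\qquad B=[x+R/2,x+R-1].$$
The edges between $A$ and $B$ have lengths in $(R,2R)$. None of them is in $S$, and their total variance is at least $(R/2)^2(2R)^{-2\alpha}$. After conditioning on the other couplings, Lemma \ref{block} and Theorem \ref{susc} give $d(a,b)\leq CR^{\alpha-1}$ for $a\in A$ and $b\in B$. Hence
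$$d(x-1,x)\leq d(x-1,a)+d(a,b)+d(b,x)\leq CR^{\alpha-1}.$$
Finally, an edge $e\notin S$ with endpoints in different intervals has length larger than $R$. The triangle inequality yields $d(e)\leq3C_0|e|^{\alpha-1}+CR^{\alpha-1}\leq C|e|^{\alpha-1}$.$\square$

\medskip
The next lemma turns this into a bound that holds for all configurations at once. For a set $F$ of edges, let $s(F)=\sum_{e\in F}|e|^{-\alpha-1}$.

\begin{lem}\label{width}
Assume {\bf A1--A2}. Let $m>n$, $F\subset E(\Lambda_m)\setminus S$ and $t\geq1$. There is a random variable $b$ such that
$$W_F(\sigma)\leq t^{-1}g_{\Lambda_m}(\sigma)+b\quad\mbox{for all }\sigma,\qquad|b|\leq\sum_{e\in F}|J_e|,\qquad\E_S\,b\leq Ct\,s(F).$$
\end{lem}

\paragraph{Proof of Lemma \ref{width}}
Write $H=H_{\Lambda_m}$ and take
$$b=t^{-1}\left[\max(H+tW_F)-\max H\right].$$
The first two properties are immediate. For the third one, let
$$\Psi_\beta(u)=\beta^{-1}\E_S\log\sum_\sigma e^{\beta(H+uW_F)(\sigma)}.$$
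This function is convex, so that $\Psi_\beta(t)-\Psi_\beta(0)\leq t\Psi_\beta'(t)$. In the Hamiltonian $H+tW_F$, the couplings of $F$ are multiplied by $1+t$. This only increases their variances, and Lemma \ref{frozen} applies. By (\ref{ibp}) and {\bf A2},
$$\Psi_\beta'(t)=(1+t)\sum_{e\in F}v_e\,d(e)\leq Ct\sum_{e\in F}|e|^{-2\alpha}|e|^{\alpha-1}=Ct\,s(F).$$
The quantity $\beta^{-1}\log\sum_\sigma e^{\beta(\cdot)}$ differs from the maximum by at most $\beta^{-1}|\Lambda_m|\log2$. Letting $\beta\to\infty$ gives the result.$\square$

\subsection{Backward iteration of the drift inequality}
\begin{prop}\label{drift}
Under {\bf A1--A2} and with the notation of Subsection \ref{env},
$$\sup_{m>n}\E_S\,U_m\leq C,\qquad\E_S\,U_n\leq\sum_{e\in S}|J_e|+CR^{-(\alpha-1)/2}.$$
\end{prop}

\paragraph{Proof of Proposition \ref{drift}}
For $m\geq n$ and $k\geq1$, let $F_{m,k}$ be the set of edges not in $S$ that join $\Lambda_m$ to $\Lambda_{m+k}\setminus\Lambda_{m+k-1}$. For fixed $m$, these sets form a partition of $\partial\Lambda_m\setminus S$, and $F_{m,k}\subset E(\Lambda_{m+k})$.

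The set $\partial\Lambda_m$ contains at most $2r$ edges of length $r$. Therefore $s(F_{m,1})\leq2\sum_{r\geq1}r^{-\alpha}$, and $s(F_{n,1})\leq2\sum_{r>R}r^{-\alpha}$. For $k\geq2$, the edges of $F_{m,k}$ are longer than $2^{m+k-2}$, so that $s(F_{m,k})\leq C2^m2^{-\alpha(m+k)}$. Since $2^n\geq R$, we obtain for all $k\geq1$
\begin{equation}\label{sums}
s(F_{m,k})\leq C2^{-\alpha k}\quad(m>n),\qquad s(F_{n,k})\leq CR^{1-\alpha}2^{-\alpha k}.
\end{equation}

Let $\gamma=(1+\alpha)/2$, so that $1<\gamma<\alpha$. Given $T\geq1$, apply Lemma \ref{width} to $F_{m,k}$, in the box $\Lambda_{m+k}$, with $t=T2^{\gamma k}$. Call $b_{m,k}$ the resulting variable. For a ground state $\sigma$, inequality (\ref{gap}) gives $g_{\Lambda_{m+k}}(\sigma)\leq U_{m+k}$. Summing over $k$ and maximizing over $\sigma\in\G(J)$, we get the drift inequality
\begin{equation}\label{dr}
U_m\leq\sum_{e\in S\cap\partial\Lambda_m}|J_e|+\frac1T\sum_{k\geq1}2^{-\gamma k}U_{m+k}+b_m,\qquad b_m=\sum_{k\geq1}b_{m,k}.
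\end{equation}
The series defining $b_m$ is dominated by the integrable variable $\sum_{e\in\partial\Lambda_m\setminus S}|J_e|$. By (\ref{sums}) and $\gamma<\alpha$,
\begin{equation}\label{bm}
\E_S\,b_m\leq CT\quad(m>n),\qquad\E_S\,b_n\leq CTR^{1-\alpha}.
\end{equation}

Consider first $m>n$, in which case $S\cap\partial\Lambda_m$ is empty. Put $u_m=\E_SU_m$. Choose $T\geq1$, depending only on $\alpha$, such that $\lambda_k=T^{-1}2^{-\gamma k}$ satisfies $\sum_k2^k\lambda_k\leq1/2$. This is possible because $\gamma>1$. There is then a constant $C_1=C_1(\alpha,\kappa)$ such that
$$u_m\leq\sum_{k\geq1}\lambda_ku_{m+k}+C_1,\qquad u_m\leq\sum_{e\in\partial\Lambda_m}\E|J_e|\leq C_12^m,\qquad m>n.$$
We claim that $u_m\leq2C_1+C_12^{m-q}$ for all $m>n$ and all integers $q\geq0$. The case $q=0$ is the second inequality. If the claim holds for $q$, the first inequality gives
$$u_m\leq\sum_{k\geq1}\lambda_k\left(2C_1+C_12^{m+k-q}\right)+C_1\leq2C_1+C_12^{m-q-1}.$$
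Letting $q\to\infty$, we find $u_m\leq2C_1$, which is the first assertion.

For the second one, use (\ref{dr}) with $m=n$ and the new value $T=R^{(\alpha-1)/2}$. By the first assertion and (\ref{bm}), the last two terms of (\ref{dr}) have total expectation at most $C/T+CTR^{1-\alpha}\leq CR^{-(\alpha-1)/2}$.$\square$

\medskip
We can now select the favourable boxes.

\begin{prop}\label{good}
Under {\bf A1--A2}, almost surely, for every $N\geq1$,
$$w_N:=\inf\left\{U(I):I\mbox{ is a finite interval containing }[-N,N]\right\}=0.$$
\end{prop}

\paragraph{Proof of Proposition \ref{good}}
The sequence $(w_N)$ is nonnegative and nondecreasing. Its limit $w$ is invariant under translation of the couplings. By {\bf A1}, the rows $(J_{i,i+r})_{r\geq1}$, $i\in\Z$, are i.i.d., so that the translation is ergodic. Hence $w$ is almost surely equal to a constant in $[0,\infty]$.

Let $\varepsilon>0$, and fix an even $R$ for which the term $CR^{-(\alpha-1)/2}$ in Proposition \ref{drift} is at most $\varepsilon$. For every $n$ with $2^n\geq R$, the set $S$ consists of exactly $2r$ edges of length $r$ for each $r\leq R$. The probability
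$$p=\P\Big(\sum_{e\in S}|J_e|\leq\varepsilon\Big)$$
is thus positive and does not depend on $n$. On this event $\E_SU_n\leq2\varepsilon$. Since $U_n\geq0$, Markov's inequality gives $\P_S(U_n\leq4\varepsilon)\geq1/2$ there. Therefore $\P(U_n\leq4\varepsilon)\geq p/2$ for all large $n$.

It follows that, with probability at least $p/2$, we have $U_n\leq4\varepsilon$ for infinitely many $n$, and then $w\leq4\varepsilon$. As $w$ is constant and $\varepsilon$ is arbitrary, $w=0$.$\square$

\subsection{Proof of Theorem \ref{main}}
We vary a single coupling and consider its critical values, as is done for short-range models in \cite{NS,AD} and for the present model in \cite{Read}.

Fix an edge $e=\{x,x+1\}$. Let $J^t$ be the family obtained from $J$ by replacing $J_e$ by $t$, and let $H^t_\Lambda$ be the corresponding Hamiltonian. By (\ref{model}), a ground state for $J^t$ with $\sigma_e=1$ remains a ground state when $t$ increases. One with $\sigma_e=-1$ remains a ground state when $t$ decreases. Define, in $[-\infty,\infty]$,
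$$a_+=\inf\{t:\sigma_e=1\mbox{ for some }\sigma\in\G(J^t)\},\qquad a_-=\sup\{t:\sigma_e=-1\mbox{ for some }\sigma\in\G(J^t)\}.$$
By monotonicity one may restrict $t$ to the rationals, so these are measurable functions of the couplings other than $J_e$. Since $J_e$ has a density, almost surely $J_e\notin\{a_+,a_-\}$.

Suppose that two elements of $\G(J)$ disagree on $e$. Then $a_+\leq J_e\leq a_-$, and outside a null set both inequalities are strict. We can thus find $t'<J_e<t''$ and configurations
$$\sigma\in\G(J^{t'})\mbox{ with }\sigma_e=1,\qquad\eta\in\G(J^{t''})\mbox{ with }\eta_e=-1.$$
By monotonicity, $\sigma$ and $\eta$ both belong to $\G(J)$. Let $I$ be any finite interval containing $x$ and $x+1$. The function $W_{\partial I}$ does not involve $J_e$. Applying (\ref{gap}) to $J^{t'}$ and to $J^{t''}$, we get
$$W_{\partial I}(\sigma)\geq H_I^{t'}(\eta)-H_I^{t'}(\sigma),\qquad W_{\partial I}(\eta)\geq H_I^{t''}(\sigma)-H_I^{t''}(\eta).$$
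The two right sides add up to $2(t''-t')$. Hence $U(I)\geq t''-t'>0$ for every such $I$. By Proposition \ref{good}, this has probability zero.

Almost surely, then, for every $x$ the product $\sigma_x\sigma_{x+1}$ is the same for all $\sigma\in\G(J)$. These products determine $\sigma$ up to a global flip. As $\G(J)$ is nonempty and invariant under this flip, it consists of exactly one pair.$\square$

\subsection{Proof of Propositions \ref{finite} and \ref{cold}}
Fix couplings for which the conclusion of Theorem \ref{main} holds.

Suppose that Proposition \ref{finite} fails for some $\Delta$. For each large $N$, there are a set $\Lambda\supset[-N,N]$, a boundary condition $\tau$ and a $(\Lambda,\tau)$-ground state that differs on $\Delta$ from both $\sigma^*$ and $-\sigma^*$. Extend it by $\tau$ to an element of $\{-1,0,1\}^\Z$. This element satisfies (\ref{model}) for all $D\subset[-N,N]$. Along a subsequence, these elements converge pointwise to some $\sigma\in\{-1,1\}^\Z$. By dominated convergence $\sigma\in\G(J)$. But $\sigma\neq\pm\sigma^*$, a contradiction.

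For Proposition \ref{cold}, let $D$ be finite and $\varepsilon>0$. Given the spins outside $D$, the Gibbs weight of $\sigma$ is $e^{2\beta W_{\partial D}(\sigma)}$ times the weight of the configuration obtained by flipping $D$. Hence $\mu_\beta(W_{\partial D}<-\varepsilon)\leq e^{-2\beta\varepsilon}$. The event on the left is open, so it has measure zero for every weak limit point of $\mu_\beta$ as $\beta\to\infty$. All limit points are therefore carried by $\G(J)=\{\sigma^*,-\sigma^*\}$, and we conclude by compactness.$\square$

\subsection{Proof of Proposition \ref{wall}}
For real $h$, let $\langle\cdot\rangle_h$ be the Gibbs average with weight $1$ and Hamiltonian $H_\Lambda-h\sigma_i\sigma_j$. Its derivative satisfies
$$\frac{d}{dh}\langle\sigma_i\sigma_j\rangle_h=-\beta\left(1-\langle\sigma_i\sigma_j\rangle_h^2\right).$$
Theorem \ref{susc} applies for each $h$. Thus, for $h_1<h_2$,
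$$\E\langle\sigma_i\sigma_j\rangle_{h_1}-\E\langle\sigma_i\sigma_j\rangle_{h_2}\leq C_0|i-j|^{\alpha-1}(h_2-h_1).$$
The law of $\Gamma_{ij}$ has no atoms, because $\Gamma_{ij}-2J_{ij}$ does not depend on $J_{ij}$. As $\beta\to\infty$, the average $\langle\sigma_i\sigma_j\rangle_h$ therefore tends almost surely to the sign of $\Gamma_{ij}-2h$. The left side above tends to $2\P(2h_1<\Gamma_{ij}<2h_2)$, which gives the stated bound.$\square$

\section{Appendix: proof of Lemma \ref{block}}\label{S6}
We may assume that $X:=X(\ell)$ is finite. The idea is to fix the relative orientation of one spin of $A$ and one spin of $B$. Once it is fixed, the response to $W_F$ is controlled by the susceptibilities inside the two blocks. Choosing the better of the two orientations then gains only an amount of order $\sqrt v$.

Fix $a\in A$ and $b\in B$. For real $t$, let
$$f(t)=\beta^{-1}\log\sum_\sigma\rho(\sigma)e^{\beta(H_A+H_B+tW_F)(\sigma)}.$$
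For $z\in\{-1,1\}$, define $f^z(t)$ in the same way, with $\rho$ replaced by $\rho\,\mathbf{1}_{\{\sigma_a\sigma_b=z\}}$. If one of these two weights vanishes identically, that value of $z$ is omitted in what follows. We write $d_t^z$ for the function $d$ associated with $f^z(t)$.

\begin{enumerate}
\item \emph{Reduction to a difference of free energies.} The function $\Phi(t)=\E f(t)$ is convex. By (\ref{ibp}), $\Phi'(0)=0$ and $\Phi'(1)=\sum_{e\in F}v_ed(e)$. In particular $\Phi(1)\geq\Phi(0)$, and
$$\sum_{e\in F}v_ed(e)\leq\Phi(2)-\Phi(1)\leq\Phi(2)-\Phi(0).$$
Set $Y^z=f^z(2)-f^z(0)$. Since $e^{\beta f(t)}=\sum_ze^{\beta f^z(t)}$, we have $f(2)-f(0)\leq\max_zY^z$. Therefore
\begin{equation}\label{a1}
\sum_{e\in F}v_ed(e)\leq\E\max_zY^z.
\end{equation}

\item \emph{The response for a fixed orientation.} Under the constraint $\sigma_a\sigma_b=z$, we have $d_t^z(a,b)=0$. Let $i'\in A$. The constraint, the weight $\rho$ and the terms $H_B$ and $tW_F$ are all independent of the couplings inside $A$. The definition of $X(\ell)$ thus gives $d_t^z(i',a)\leq X$. In the same way, $d_t^z(b,j')\leq X$ for $j'\in B$. By the triangle inequality, $d_t^z(e)\leq2X$ for every $e\in F$. Formula (\ref{ibp}) now yields
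\begin{equation}\label{a2}
\E Y^z=\int_0^2t\sum_{e\in F}v_e\,d_t^z(e)\,dt\leq4vX.
\end{equation}

\item \emph{The choice of the orientation.} Let $M^z$ be the conditional expectation of $Y^z$ given the couplings in $E(A)\cup E(B)$. By convexity $Y^z\geq2(f^z)'(0)$, and the right side has conditional mean zero. Hence $M^z\geq0$. Moreover $|\partial Y^z/\partial J_e|\leq2$ for $e\in F$, so the Gaussian Poincar\'e inequality gives $\E(Y^z-M^z)^2\leq4v$. Using (\ref{a2}), we obtain
\begin{equation}\label{a3}
\E\max_zY^z\leq\sum_z\E M^z+\Big(\sum_z\E(Y^z-M^z)^2\Big)^{1/2}\leq8vX+\sqrt{8v}.
\end{equation}

\item \emph{Conclusion.} By (\ref{a1}) and (\ref{a3}), the average of $d(e)$ over $e\in F$, with weights $v_e/v$, is at most $8X+3v^{-1/2}$. Some pair $i'\in A$, $j'\in B$ thus satisfies $d(i',j')\leq8X+3v^{-1/2}$. For any $i\in A$ and $j\in B$, the definition of $X(\ell)$ gives $d(i,i')\leq X$ and $d(j',j)\leq X$. Hence
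$$d(i,j)\leq d(i,i')+d(i',j')+d(j',j)\leq10X+3v^{-1/2}.\qquad\square$$
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{AD} L.-P. Arguin and M. Damron.
On the number of ground states of the Edwards--Anderson spin glass model.
\emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 50:28--62, 2014.

\bibitem{BMY} A.~J. Bray, M.~A. Moore, and A.~P. Young.
Lower critical dimension of metallic vector spin-glasses.
\emph{Phys. Rev. Lett.}, 56:2641--2644, 1986.

\bibitem{COE} M. Campanino, E. Olivieri, and A.~C.~D. van Enter.
One dimensional spin glasses with potential decay $1/r^{1+\varepsilon}$. Absence of phase transitions and cluster properties.
\emph{Comm. Math. Phys.}, 108:241--255, 1987.

\bibitem{ES} A.~L. Efros and B.~I. Shklovskii.
Coulomb gap and low temperature conductivity of disordered systems.
\emph{J. Phys. C}, 8:L49--L51, 1975.

\bibitem{EEL} E.~O. Endo, A.~C.~D. van Enter, and A. Le~Ny.
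The roles of random boundary conditions in spin systems.
arXiv:1911.10490, 2019.

\bibitem{FH} D.~S. Fisher and D.~A. Huse.
Equilibrium behavior of the spin-glass ordered phase.
\emph{Phys. Rev. B}, 38:386--411, 1988.

\bibitem{GNS} A. Gandolfi, C.~M. Newman, and D.~L. Stein.
Exotic states in long-range spin glasses.
\emph{Comm. Math. Phys.}, 157:371--387, 1993.

\bibitem{Khanin} K.~M. Khanin.
Absence of phase transitions in one-dimensional long-range spin systems with random Hamiltonian.
\emph{Theoret. and Math. Phys.}, 43:445--449, 1980.

\bibitem{Kifer} Y. Kifer.
Perron--Frobenius theorem, large deviations, and random perturbations in random environments.
\emph{Math. Z.}, 222:677--698, 1996.

\bibitem{KAS} G. Kotliar, P.~W. Anderson, and D.~L. Stein.
One-dimensional spin-glass model with long-range random interactions.
\emph{Phys. Rev. B}, 27:602--605, 1983.

\bibitem{NS} C.~M. Newman and D.~L. Stein.
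Are there incongruent ground states in 2D Edwards--Anderson spin glasses?
\emph{Comm. Math. Phys.}, 224:205--218, 2001.

\bibitem{Read} N. Read.
Triviality of the ground-state metastate in long-range Ising spin glasses in one dimension.
\emph{Phys. Rev. E}, 97:012134, 2018. arXiv:1709.05270.

\bibitem{Read2} N. Read.
Complexity as information in spin-glass Gibbs states and metastates: upper bounds at nonzero temperature and long-range models.
arXiv:2108.11849, 2021.

\bibitem{Truquet} L. Truquet.
Ergodic properties of some Markov chains models in random environments.
arXiv preprint, August 2021.

\end{thebibliography}
\end{document}
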